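\documentclass[11pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}{\addvspace{\medskipamount}\par\noindent{\it Proof}.}
{\unskip\nobreak\hfill$\Box$\par\addvspace{\medskipamount}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\mathbb M}
\newcommand{\bS}{\mathbb S}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Subelliptic Heat Kernel in Complex Time\\ and the Sharp Multiplier Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
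We find the growth exponent of the $L^1$ norm of the complex-time heat kernel on all free step-two groups and on their CR analogues. From it we obtain sharp Mihlin--H\"ormander exponents that exceed half the topological dimension. This answers in the negative a question going back to M\"uller--Stein and Hebisch. For instance, on the ten-dimensional free group with four generators the exponent is $6$. We also show that half the homogeneous dimension is asymptotically optimal among step-two groups, and we give compact counterexamples fibered over $\mathbb{CP}^n$. The extra growth comes from the curvature of the cone of abnormal covectors.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the heat kernel $p_z$ of a sub-Laplacian $L$ at complex times $z$, and the functional calculus that it governs. Fix a nonzero $\chi_0\in C_c^\infty(0,\infty)$. The \emph{sharp Mihlin--H\"ormander exponent} $\varsigma(L)$ is the infimum of the numbers $s>1/2$ such that
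\begin{equation}\label{MH}
\|F(-L)\|_{L^p\to L^p}\le C_p\Big(|F(0)|+\sup_{r>0}\|\chi_0F(r\,\cdot)\|_{H^s}\Big)
\end{equation}
for all $1<p<\infty$ and all bounded Borel functions $F$. On Euclidean spaces, Heisenberg groups and CR spheres it equals $d/2$, where $d$ is the topological dimension. We show that this is not a general law, and we compute the true value on two families of models.

The first family comes from the Hopf fibration $\bS^{2n+1}\to\mathbb{CP}^n$, whose subelliptic heat kernel was computed by Baudoin and Wang \cite{BW}. That fibration is a quotient of $SU(n+1)\to\mathbb{CP}^n$, and the tangent group of the latter is $G_n(\C)=\C^n\times\mathfrak u(n)$. The real analogue $SO(n+1)\to\bS^n$ has as tangent group the free step-two group $G_n(\R)=\R^n\times\mathfrak{so}(n)$, often denoted by $N_{n,2}$. On these groups we prove (Theorem \ref{thm-heat}) that, as $|z|/\mathrm{Re}\,z\to\infty$,
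\[
\|p_z\|_{L^1}=\left(\frac{|z|}{\mathrm{Re}\,z}\right)^{D/2+o(1)},
\]
where
\begin{equation}\label{defD}
D=d+\binom{n-1}{2}\ \text{ on }G_n(\C),\qquad D=d+\sum_{i\ge1}(2n+1-8i)_+\ \text{ on }G_n(\R).
\end{equation}
We have $D>d$ for $n\ge3$ in the complex case and for $n\ge4$ in the real case. For all these $n$ we obtain (Theorem \ref{thm-mult})
\[
\varsigma(L)=\frac{D+1}{2}>\frac d2 .
\]
The inequality $\varsigma\ge(D+1)/2$ passes to $SU(n+1)$, to $SO(n+1)$, and to every complete sub-Riemannian manifold having one of these tangent groups at some point (Theorem \ref{thm-manifold}). We also give step-two groups for which $\varsigma/(Q/2)\to1$ and $\varsigma/(d/2)\to2$, where $Q$ is the homogeneous dimension (Theorem \ref{thm-Q}).

The mechanism is the following. After a Fourier transform in the center, $-L$ becomes a Landau Hamiltonian whose magnetic field is a skew matrix $\mu$. The singular matrices $\mu$ are the covectors of abnormal curves, and they form a curved cone. At distance $1/t$ from this cone, Landau levels of index about $t$ have bounded energy. There $e^{itL}$ oscillates across the cone at frequency $t^2$ rather than $t$, and each curved direction of the cone contributes a factor $t$ to the $L^1$ norm rather than $t^{1/2}$.

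Let us place these results in the literature. Explicit heat kernel formulas have been a main tool of subelliptic analysis since Gaveau \cite{Ga} (see \cite{BW}, \cite{BHY}, \cite{Cy}, \cite{LMZ}). On stratified groups, Christ \cite{Ch} and Mauceri--Meda \cite{MaMe} proved that $\varsigma\le Q/2$. M\"uller--Stein \cite{MS} and Hebisch \cite{He} then discovered that $\varsigma=d/2$ on Heisenberg and related groups, which raised the question whether this always holds. It was confirmed on $SU(2)$ \cite{CS}, on CR and quaternionic spheres \cite{CKS}, \cite{ACMM}, on $G_3(\R)$ \cite{MM1}, and on step-two groups of dimension at most $7$ or with second layer of dimension at most $2$ \cite{MM2}. Martini and M\"uller \cite{MM3} proved that $d/2\le\varsigma<Q/2$ on every step-two group, and their lower bound was extended to general sub-Laplacians in \cite{MMN}. To our knowledge, no sub-Laplacian on a stratified group or an equiregular compact manifold was known to have $\varsigma>d/2$.

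The closest earlier work is \cite{MM3}, where the lower bound $d/2$ is obtained from Mehler's formula by stationary phase near $\mu=0$. We use that idea in the directions transverse to the singular cone. Our upper bound combines Plancherel's theorem with a localization of the kernel, in the tradition of \cite{He} and \cite{MS}, and its angular scales are modelled on those of \cite{SSS}.

\section{The sub-Laplacian on $G_n(\K)$}

\subsection{Geometry of the model groups}

Let $\K$ be $\R$ or $\C$, and regard $V=\K^n$ as a real Euclidean space. Let $K$ be $SO(n)$ or $U(n)$ accordingly. Its Lie algebra $\fk$ carries the inner product $\ip u\mu=\frac12\mathrm{tr}_\R(u^*\mu)$. For a subspace $\fz\subset\fk$, let $G(\fz)$ be $V\times\fz$ with the law
\[
(x,u)(x',u')=\big(x+x',u+u'+\tfrac12[x,x']\big),\qquad \ip{[x,x']}{\mu}=\ip{\mu x}{x'}\quad(\mu\in\fz).
\]
This is a stratified group with dilations $(x,u)\mapsto(rx,r^2u)$, and
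\[
d=\dim_\R V+\dim\fz,\qquad Q=\dim_\R V+2\dim\fz .
\]
We set $G_n(\K)=G(\fk)$. Thus $d=n^2+2n$ for $G_n(\C)$ and $d=n(n+1)/2$ for $G_n(\R)$.

We shall need the roots of $\fk$. Split $V$ into coordinate planes $V_1,\dots,V_r$, which are complex lines if $\K=\C$, together with a line $V_0$ if $\K=\R$ and $n$ is odd. We write $v_{ij}$ for the blocks of a matrix $v$ in this splitting. For $v\in\fk$ and $i\ge1$ we have $v_{ii}=v_iJ$, where $J$ is the rotation by a right angle. A vector $b\in\R^r$ is identified with the block diagonal matrix with blocks $b_iJ$, so that $\ip vb=\sum v_ib_i$.

The positive roots $\alpha$ are the $b_i-b_j$, $i<j$, if $\K=\C$. If $\K=\R$ they are the $b_i\pm b_j$, and also the $b_i$ when $n$ is odd. We say that $\alpha$ \emph{joins} $i$ and $j$, with $j=0$ for $\alpha=b_i$. The real root space $\fk_\alpha$ is a plane of matrices supported in the blocks $(i,j)$ and $(j,i)$. It has an orthonormal basis $A,A'$ with
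\[
[b,A]=\alpha(b)A',\qquad[b,A']=-\alpha(b)A.
\]
With $\Delta=\prod_\alpha\alpha$, Weyl's integration formula reads
\[
\int_\fk f(\mu)\,d\mu=c\int_K\int_{\R^r}f(\gamma b\gamma^{-1})\Delta(b)^2\,db\,d\gamma .
\]

\subsection{The sub-Laplacian and Mehler's formula}

Let $L=\sum X_i^2$, where the $X_i$ are the left-invariant fields on $G(\fz)$ given by an orthonormal basis of $V$. For $\mathrm{Re}\,z>0$, the convolution kernel of $e^{zL}$ is the Schwartz function (see \cite{Ga}, \cite{Cy})
\[
p_z(x,u)=(2\pi)^{-\dim\fz}\int_\fz e^{i\ip u\mu}h_z(x,\mu)\,d\mu,
\]
where
\begin{equation}\label{mehler}
h_z(x,\mu)=(4\pi z)^{-\dim_\R V/2}\det\left(\frac{zM}{\sinh zM}\right)^{1/2}e^{-\frac14\ip{M\coth(zM)x}{x}}.
\end{equation}
Here $M=i\mu$ is a Hermitian operator on $V\otimes_\R\C$. We use the notation $h_z$ for skew matrices on any Euclidean space. It is multiplicative over orthogonal $\mu$-invariant splittings. On a plane where $\mu=bJ$, with $g(b)=b\coth zb$,
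\begin{equation}\label{laguerre}
h_z(y,b)=\frac{b\,e^{-g(b)|y|^2/4}}{4\pi\sinh zb}=\frac{|b|}{2\pi}\sum_{m\ge0}e^{-z(2m+1)|b|}\mathcal L_m\big(|b||y|^2/2\big).
\end{equation}
The Laguerre functions $\mathcal L_m(s)=e^{-s/2}L_m(s)$ are orthonormal on $(0,\infty)$ and bounded by $1$. The recurrence $2s\mathcal L_m'=(m+1)\mathcal L_{m+1}-\mathcal L_m-m\mathcal L_{m-1}$ gives
\begin{equation}\label{lagder}
|(s\partial_s)^N\mathcal L_m|\le C_N(m+1)^N .
\end{equation}

From now on $R$ is large, $R\le t\le2R$, and $z=1+it$. The number $\eps>0$ is arbitrarily small and $N$ is an arbitrary nonnegative integer. The constants in $\lesssim$ and $\approx$ may depend on $\eps$ and $N$, but exponents denoted by $C$ do not.

\begin{lemma}\label{lem-symbol}
For every skew matrix $\mu$,
\begin{equation}\label{L2}
\int|h_z(y,\mu)|^2dy\lesssim e^{-c|\mu|}.
\end{equation}
If all the eigenvalues $b$ of $i\mu$ satisfy $R^{-1}+\min(|b|,1)\approx\beta$, then
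\begin{equation}\label{symbol}
|\partial_y^Nh_z(y,\mu)|+(\beta/R)^N|\partial_\mu^Nh_z(y,\mu)|\lesssim R^Ce^{-c|\mu|}e^{-c\beta^2|y|^2}.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\mathrm{Re}\,g=\frac{b\sinh b\cosh b}{|\sinh zb|^2}\ge b\tanh b,\qquad |g|^2\le b\coth b\cdot\mathrm{Re}\,g .
\]
By the first identity, a plane contributes a constant times $b/\sinh2b$ to (\ref{L2}). A line in $\ker\mu$ contributes a constant. This proves (\ref{L2}).

Put $q(M)=\ip{M\coth(zM)y}{y}$ and $\rho_l=(zM+i\pi l)^{-1}$ for $l\in\Z\setminus\{0\}$. Since $|zb+i\pi l|\ge\max(|b|,\pi|l|/|z|)$,
\[
\|\rho_l\|\lesssim\min(\beta^{-1},R/|l|).
\]
The expansion $M\coth zM=z^{-1}+\sum_lM\rho_l$, summed symmetrically, gives
\[
\mathrm{Re}\,q(M)=|z|^{-2}|y|^2+\sum_l|M\rho_ly|^2 .
\]
It follows that
\begin{equation}\label{coercive}
|y|^2+\sum_l|\rho_ly|^2+\Big|\sum_l\rho_ly\Big|^2\lesssim\beta^{-2}\,\mathrm{Re}\,q(M).
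\end{equation}
Indeed, this may be checked on each eigenspace. The third term is bounded by a constant times the first two, because $\coth w-1/w$ is bounded away from its simple poles. If $|tb|\le1$, then $\beta\approx1/R$ and $\sum|\rho_l|^2\lesssim1$. Otherwise $|b|\gtrsim\beta$ and $\mathrm{Re}\,g\gtrsim\beta^2$.

Let $E$ be a complex matrix with $\|E\|\le c_0\beta/R$, where $c_0$ is small, and let $\tilde\rho_l$ be the resolvents for $M+E$. Then $\|\tilde\rho_l\|\le2\|\rho_l\|$, and the resolvent identity gives
\[
(M+E)\tilde\rho_l-M\rho_l=E\rho_l-zM\rho_lE\rho_l-i\pi lz\,\rho_lE\tilde\rho_lE\rho_l .
\]
The $\rho_l$ are normal. Hence by (\ref{coercive}) and the Cauchy--Schwarz inequality,
\[
|q(M+E)-q(M)|\lesssim\left(\frac{\|E\|}{\beta^2}+\frac{R\|E\|}{\beta}+\frac{R^2\|E\|^2}{\beta^2}\right)\mathrm{Re}\,q(M)\lesssim c_0\,\mathrm{Re}\,q(M).
\]
So $\mathrm{Re}\,q(M+E)\gtrsim\beta^2|y|^2$. The eigenvalues of $z(M+E)$ are within $O(c_0\beta)$ of those of $zM$, and thus stay at distance $\gtrsim\beta$ from $i\pi(\Z\setminus\{0\})$. The determinant in (\ref{mehler}) is therefore nonzero and $O(R^Ce^{-c|\mu|})$ on this complex ball. Cauchy's estimates give the bound on $\partial_\mu^Nh_z$. The bound on $\partial_y^Nh_z$ follows from $|g|^2\le(1+|b|)\mathrm{Re}\,g$ and $\mathrm{Re}\,g\gtrsim\beta^2$.
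\end{proof}

When $|\mu|\lesssim1/t$, the phase of (\ref{mehler}) is described by the function
\[
\phi(Y,\nu)=\tfrac14\ip{(i\nu)\cot(i\nu)Y}{Y},
\]
where $Y\in\K^j$ and $\nu$ is a skew-Hermitian $j\times j$ matrix over $\K$ with $\|\nu\|<\pi$. The operator convexity used in the next proof was exploited by H.-Q. Li \cite{Li} in his study of the distance.

\begin{lemma}\label{lem-base}
There is a point $(Y_0,\nu_0)$ at which $\partial_\nu^2\phi$ is nondegenerate, and at which $Y_0$ and the range of $u_0=-\nabla_\nu\phi$ together span $\K^j$.
\end{lemma}

\begin{proof}
We have $w\cot w=1+\sum_{l\ge1}\big(2-\frac{\pi l}{\pi l-w}-\frac{\pi l}{\pi l+w}\big)$. The operators $B_{l,\pm}=(\pi l\pm i\nu)^{-1}$ are positive. The second derivative of $\phi$ in a direction $E$ is
\[
-\tfrac12\sum_{l,\pm}\pi l\,\big|B_{l,\pm}^{1/2}EB_{l,\pm}Y\big|^2 .
\]
Choose $\nu$ with simple spectrum on $\K^j\otimes_\R\C$, and $Y$ with a nonzero component in each eigenspace. The vectors $B_{l,\pm}Y$ span that space, so the Hessian is negative definite. Near this point the map $(Y,\nu)\mapsto(Y,-\nabla_\nu\phi)$ is open. The spanning condition holds on a dense set of pairs $(Y,u)$, since a generic skew-Hermitian matrix has corank at most one.
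\end{proof}

\section{The subelliptic heat kernel in complex time}

\subsection{Lower bound near the abnormal cone}

Write $n=j+k$ with $j\ge1$, and $x=(x_1,x_2)\in\K^j\oplus\K^k$. In this subsection, matrix blocks refer to this splitting. Let $\fz$ consist of the matrices in $\fk$ whose lower right block belongs to a space $\mathcal S$. We consider two cases.
\begin{itemize}
\item[(I)] $\mathcal S$ is the space of all skew-Hermitian $k\times k$ matrices, and $k$ is even if $\K=\R$. Then $G(\fz)=G_n(\K)$. Let $a_4$ be the dimension of a regular adjoint orbit in $\mathcal S$, which is $k(k-1)$ if $\K=\C$ and $k(k-2)/2$ if $\K=\R$.
\item[(II)] $\K=\C$, $k\ge1$ and $\mathcal S=i\R\,\mathrm{Id}$. Let $a_4=0$.
\end{itemize}
Let $a_1,a_2,a_3$ be the real dimensions of $\K^j$, of the skew-Hermitian $j\times j$ matrices, and of the $k\times j$ matrices. Put
\[
D'=a_1+a_2+2a_3+a_4 .
\]
The coefficient $2$ of $a_3$ is the source of the new exponents.

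\begin{proposition}\label{prop-lower}
There are $c>0$ and functions $T_t$ on $G(\fz)$, indexed by $t\in\mathcal T=(R+\Z)\cap[R,(1+c)R]$, such that
\[
\int p_{1+it}\,\overline{T_t}\gtrsim R^{D'/2},\qquad\|T_t\|_2\lesssim R^C,\qquad\|T_t\|_\infty\lesssim R^{C\eps}.
\]
If $k\ge1$, we have the stronger bound
\begin{equation}\label{disjoint}
\sup_{x,u}\sum_{t\in\mathcal T}|T_t(x,u)|\lesssim R^{C\eps}.
\end{equation}
\end{proposition}

\begin{proof}
Assume first that $k\ge1$.

\medskip\noindent\emph{Coordinates.}
Fix an invertible $\sigma_0\in\mathcal S$. In case (I), take it block diagonal with distinct positive frequencies $b_i$. For a $k\times j$ matrix $Z$ near $0$, $\sigma\in\mathcal S$ near $\sigma_0$ and $\nu$ near $\nu_0$, set
\[
\mu=\begin{pmatrix}\nu/R+Z^*\sigma Z&Z^*\sigma\\ \sigma Z&\sigma\end{pmatrix}.
\]
These are coordinates on an open subset of $\fz$. The measure $d\mu$ is $R^{-a_2}d\nu\,dZ\,d\sigma$ times a smooth positive function of $\sigma$. Moreover
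\begin{equation}\label{pairing}
\ip u\mu=R^{-1}\ip{u_{11}}\nu+\ip{\tilde u(Z)}\sigma,
\end{equation}
where $\tilde u(Z)$ is the projection on $\mathcal S$ of $Zu_{11}Z^*+Zu_{12}+u_{21}Z^*+u_{22}$. Since $\sigma$ is invertible,
\begin{equation}\label{Zgrad}
|\nabla_Z\ip u\mu|\approx|Zu_{11}+u_{21}| .
\end{equation}

When $\nu/R$ is replaced by $0$, the kernel of $\mu$ is $\{Zx_1+x_2=0\}$, which does not depend on $\sigma$. The spectral subspace of the small eigenvalues is a smooth function of $(\nu/R,Z,\sigma)$. Choose $\gamma\in K$ as a smooth function of this subspace, equal to the identity at the subspace $\K^j$, so that $\gamma^{-1}\mu\gamma=\mathrm{diag}(\mu',\mu'')$. Write $\gamma^{-1}x=(y',y'')$. Then
\[
h_z(x,\mu)=h_z(y',\mu')\,h_z(y'',\mu''),
\]
and $\mu''$ is near $\sigma_0$.

\medskip\noindent\emph{The test functions.}
Let $b_i>0$ be the frequencies of $\mu''$, and let $y_i''$ be the components of $y''$ in the corresponding planes. Put
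\[
\omega(\mu'')=\sum_i(2m_i+1)b_i,\qquad \ell(y'',\mu'')=\prod_i\mathcal L_{m_i}\big(b_i|y_i''|^2/2\big),
\]
with $m_i=i$ in case (I) and $m_i=0$ in case (II). Both functions are smooth in $\mu''$, and $\ell$ is a Schwartz function of $y''$. In case (I) this holds because the frequencies are simple. In case (II) we have $\omega=\frac12\mathrm{tr}_\R|\mu''|$ and $\ell=\exp(-\frac14\ip{|\mu''|y''}{y''})$, where $|\mu''|=(\mu''^*\mu'')^{1/2}$. By (\ref{laguerre}),
\begin{equation}\label{level}
\int h_z(y'',\mu'')\,\ell(y'',\mu'')\,dy''=e^{-z\omega(\mu'')}.
\end{equation}
Let $\chi\ge0$ be a smooth bump function supported in a sufficiently small fixed neighborhood of $(Y_0,\nu_0,0,\sigma_0)$. Define
\[
T_t(x,u)=R^{D'/2+a_2}\int_\fz e^{i\ip u\mu}\,\chi\Big(\frac{y'}R,\nu,Z,\sigma\Big)\,h_z(y',\mu')\,e^{-it\omega(\mu'')}\,\ell(y'',\mu'')\,d\mu .
\]
For small $c$, the norm $\|t\mu'\|$ stays below a constant smaller than $\pi$ on the support of $\chi$, and so $|h_z(y',\mu')|\approx R^{-a_1/2}$ there. Plancherel's theorem gives $\|T_t\|_2\lesssim R^C$. Together with (\ref{level}), it also gives
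\[
\int p_z\overline{T_t}=R^{D'/2+a_2}\iint\chi\,|h_z(y',\mu')|^2e^{-\omega(\mu'')}\,dy'\,d\mu\approx R^{D'/2}.
\]

\medskip\noindent\emph{The phase.}
It remains to prove (\ref{disjoint}). Fix $(x,u)$. Terms which are $O(R^{-N})$ for every $N$, uniformly in $(x,u,t)$, will be discarded. By the decay of $\ell$ we may assume $|x|\lesssim R$.

Put $s=t/R$. In the next display, $O(1)$ denotes a smooth function of $(x/R,\nu,Z,\sigma,s,1/R)$ with bounded derivatives. Taylor's formula in $\nu/R$ gives
\begin{align*}
y'/R&=Y+R^{-1}O(1),& y''&=P(Z)(Zx_1+x_2)+O(1),\\
R\mu'&=S(Z)^*\nu S(Z)+R^{-1}O(1),& \omega(\mu'')&=\omega_0(Z,\sigma)+R^{-1}O(1).
\end{align*}
Here $Y$ depends only on $(x/R,Z)$, the matrices $P(Z)$ and $S(Z)$ are the identity at $Z=0$, and $\omega_0$ is positive and homogeneous of degree one in $\sigma$. Inserting this in (\ref{mehler}) we get
\begin{equation}\label{osc}
T_t(x,u)=R^{a_2/2+a_3+a_4/2}\iiint e^{i\Phi}\,\mathcal A\;d\nu\,dZ\,d\sigma,
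\end{equation}
with
\[
\Phi=\ip u\mu+Rs^{-1}\phi\big(Y,sS^*\nu S\big)-t\,\omega_0(Z,\sigma).
\]
The amplitude is supported where $\chi$ is, and for all $l,l'$,
\[
|\partial_Z^l\,\partial_{\nu,\sigma}^{l'}\mathcal A|\lesssim R^l\,(1+|Zx_1+x_2|)^{-N}.
\]

\medskip\noindent\emph{Localization in $Z$.}
By (\ref{pairing}), integration by parts in $\nu$ allows us to assume that $u_{11}/R^2$ is close to $u_0$. By the decay of $\mathcal A$ and the support of $\chi$, we may assume that $x_1/R$ is close to $Y_0$. Both distances can be made as small as we wish by shrinking $c$ and the support of $\chi$.

Insert in (\ref{osc}) a smooth cutoff to the region
\begin{equation}\label{loc1}
|Zu_{11}+u_{21}|\le R^{1+\eps}.
\end{equation}
In the complementary term we integrate by parts in $Z$ against $e^{i\ip u\mu}$. The gradient (\ref{Zgrad}) is $\gtrsim R^{1+\eps}$, the Hessian is $O(R^2)$, and each derivative of the other factors costs $O(R)$. Every integration by parts thus gains $R^{-\eps}$, and this term is discarded. We may then also restrict the integral to $|Zx_1+x_2|\le R^\eps$.

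By Lemma \ref{lem-base}, the map $Z\mapsto(Zu_{11}/R^2,Zx_1/R)$ is injective with a uniform lower bound. Hence the remaining $Z$ lie in a set of diameter $O(R^{\eps-1})$. This set is independent of $t$ and has measure $O(R^{-a_3+C\eps})$.

\medskip\noindent\emph{Localization in $\sigma$ and $t$.}
For fixed $Z$, the part of $\Phi$ depending on $\sigma$ is $\psi(\sigma)=\ip{\tilde u}\sigma-t\omega_0$. Its derivatives of order at least two are $O(R)$. Integration by parts in $\sigma$ therefore allows us to insert a smooth cutoff to
\begin{equation}\label{loc2}
|\tilde u-t\nabla_\sigma\omega_0|\le R^{1/2+\eps}.
\end{equation}
This cutoff is homogeneous of degree zero in $\sigma$, while $\psi$ is homogeneous of degree one. Integrating by parts along rays, we may further insert a cutoff to
\begin{equation}\label{loc3}
\left|\frac{\ip{\tilde u}\sigma}{\omega_0(Z,\sigma)}-t\right|\le R^\eps .
\end{equation}

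Whatever $t\in\mathcal T$ is, (\ref{loc2}) forces the direction of $\nabla_\sigma\omega_0$ to be within $O(R^{\eps-1/2})$ of the direction of $\tilde u$. We claim that this confines $\sigma$ to a set of measure $O(R^{-a_4/2+C\eps})$. There is nothing to prove in case (II). In case (I), at $Z=0$, the gradient sends a conjugate of $(b_i)$ to the same conjugate of $(2m_i+1)$. It is thus a submersion onto a regular orbit, and this orbit lies in a sphere. So the direction of $\nabla_\sigma\omega_0$ has rank at least $a_4$ as a function of $\sigma$, uniformly near $(0,\sigma_0)$. This proves the claim.

\medskip\noindent\emph{Conclusion.}
None of the inserted cutoffs depends on $\nu$. By Lemma \ref{lem-base} and stationary phase, the integral in $\nu$ is $O(R^{-a_2/2})$ for each $(Z,\sigma,t)$. The remaining pairs $(Z,\sigma)$ lie in a set, independent of $t$, of measure $O(R^{-a_3-a_4/2+C\eps})$. By (\ref{loc3}), each pair contributes to $O(R^\eps)$ values of $t\in\mathcal T$. Summing (\ref{osc}) over $t$ gives (\ref{disjoint}).

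If $k=0$, the variables $Z,\sigma,y''$ are absent. Stationary phase in $\nu$ then gives $|T_t|\lesssim1$.
\end{proof}

In case (I), direct computation gives
\begin{equation}\label{count}
D'-d=\sum_{i=1}^k(2n-1-4i)\quad(\K=\C),\qquad D'-d=\sum_{i=1}^{k/2}(2n+1-8i)\quad(\K=\R).
\end{equation}
Choose $k$ so that exactly the positive terms are kept. Since $\sum_{i\ge1}(2n-1-4i)_+=\binom{n-1}2$, we obtain $D'=D$, with $D$ as in (\ref{defD}). For this choice, $k\ge1$ precisely when $D>d$.

\subsection{Upper bound}

We now work on $G_n(\K)$, and matrix blocks refer again to the splitting of Section 2.1.

\begin{proposition}\label{prop-upper}
For $0\le\eta\le1$, $\eps>0$ and $t\in\R$,
\[
\int|p_{1+it}(x,u)|\,(1+|x|+|u|^{1/2})^\eta\,dx\,du\lesssim(1+|t|)^{D/2+\eta+\eps}.
\]
\end{proposition}

The estimate is clear for bounded $t$. By conjugation we may therefore assume $R\le t\le2R$, with $R$ a large power of two. We shall cut the kernel into pieces, find a set on which each piece lives, and measure this set.

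Take a smooth dyadic partition $1=\sum_\delta\chi_\delta$ of $\R$, indexed by $\delta\in\{1,\frac12,\dots,\frac1R\}$. The function $\chi_\delta$ is supported in $\{\delta/2\le|s|\le2\delta\}$, except that the upper constraint is dropped for $\delta=1$ and the lower one for $\delta=1/R$. By Weyl's formula, $p_z$ is a constant times a sum of $O((\log R)^C)$ terms
\[
P(x,u)=\int_K\Psi(\gamma^{-1}x,\gamma^{-1}u\gamma)\,d\gamma,
\]
where
\begin{gather*}
\Psi(y,v)=\int_{\R^r}\varphi(b)\Delta(b)^2h_z(y,b)e^{i\ip vb}\,db,\\
\varphi(b)=\prod_{i=1}^r\chi_{\beta_i}(b_i)\prod_\alpha\chi_{\delta_\alpha}(\alpha(b)).
\end{gather*}
Fix one term with $\varphi\not\equiv0$. If $V_0$ is present, put $\beta_0=1/R$. Let $\delta_i$ be the minimum of $\beta_i$ and of the $\delta_\alpha$ over the roots joining $i$ to another index.

Nearly equal eigenvalues need separate treatment. Call a root \emph{resonant} if it lies in the linear span of the roots with $\delta_\alpha=1/R$. On the support of $\varphi$, resonant roots are $O(1/R)$, and all other roots satisfy $|\alpha(b)|\ge\delta_\alpha/2$. The diagonal matrices and the resonant root spaces span the Lie algebra $\fh$ of a compact connected subgroup $H$, the centralizer of a torus.

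The resonant roots connect the indices into \emph{clusters} $I$. We have $\fh=\bigoplus_I\fh_I$, where $\fh_I$ acts on $\bigoplus_{i\in I}V_i$. In a cluster with more than one index, the $\beta_i$ are comparable and $\delta_i\approx1/R$. There we replace the $\beta_i$ by their minimum and the $\delta_i$ by $1/R$, leaving $\varphi$ unchanged.

Define
\[
U_i=\frac R{\beta_i},\qquad\tau_i=\frac1{\beta_i\delta_i}\le U_i,\qquad w_{ii}=U_i,\qquad\theta_{ii}=1,
\]
and, for $i\ne j$,
\[
w_{ij}=\min\Big(U_i,\,U_j,\,\sqrt{\max(U_i,U_j)\min(\tau_i,\tau_j)}\Big),\qquad\theta_{ij}=\frac{w_{ij}}{\max(U_i,U_j)}.
\]
We write $w_\alpha=w_{ij}$ and $\theta_\alpha=\theta_{ij}$ when $\alpha$ joins $i$ and $j$. The weights depend only on the clusters, so the norms
\[
\|y\|^2=\sum_i\beta_i^2|y_i|^2,\qquad\|v\|^2=\sum_{i,j}|v_{ij}|^2/w_{ij}^2
\]
are $H$-invariant. The set on which $P$ lives will be the $K$-orbit of
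\[
\mathcal B_\lambda=\big\{(y,v):\ \|y\|\le\lambda,\ \ \|v\|\le\lambda,\ \ \mathrm{dist}(v_i,t\Z)\le\lambda\tau_i\ \text{ for }1\le i\le r\big\}
\]
with $\lambda=R^\eps$. Denote this orbit by $\Omega$.

\begin{lemma}\label{lem-box}
Call a matrix $B$ admissible if $|B_{ij}|\lesssim\theta_{ij}$ for all $i,j$. If $B$ and $B'$ are admissible, then $\|BvB'^*\|\lesssim\|v\|$. Moreover
\begin{equation}\label{volume}
|\Omega|\lesssim R^{C\eps}R^{\dim V_0}\prod_{i=1}^r\frac{U_i}{\beta_i^2}\min\Big(1,\frac{\tau_i}R\Big)\prod_\alpha\Big(\frac{w_\alpha}{\theta_\alpha}\Big)^2 ,
\end{equation}
where $\dim V_0=0$ if $V_0$ is absent.
\end{lemma}

\begin{proof}
The definitions give
\begin{equation}\label{weights}
w_{kl}\le\min(U_k,U_l),\qquad\theta_{ik}\le\frac{\min(U_i,U_k)}{\max(U_i,U_k)},\qquad\theta_{ik}^2\le\frac{\tau_i}{\max(U_i,U_k)}\quad(k\ne i).
\end{equation}
For the first assertion we must show that $\theta_{ik}w_{kl}\theta_{jl}\lesssim w_{ij}$. The first two inequalities in (\ref{weights}) bound the left side by $\min(U_i,U_j)$, which settles the case $i=j$. For $i\ne j$, the left side is also at most
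\[
\sqrt{\tau_iU_j}\ \text{ if }k\ne i,\qquad\sqrt{\tau_i\max(U_i,U_j)}\ \text{ if }k=i\ne l,\qquad w_{ij}\ \text{ if }k=l=i .
\]
The same bounds hold with $(i,k)$ and $(j,l)$ exchanged, and the assertion follows.

The inequalities (\ref{weights}) also give $\theta_{ik}\theta_{kj}\le\theta_{ij}$. Hence, for a small constant $c_0$, the set
\[
\mathcal U=\exp\{B\in\fk:\ |B_{ij}|\le c_0\theta_{ij}\text{ for all }i,j\}
\]
consists of admissible matrices. Its Haar measure is $\approx\prod_\alpha\theta_\alpha^2$.

Let $\gamma\in\mathcal U$ and $(y,v)\in\mathcal B_\lambda$. We know that $\|\gamma v\gamma^*\|\lesssim\lambda$, and $\|\gamma y\|\lesssim\lambda$ because $\theta_{ik}\le\beta_k/\beta_i$. In the sum
\[
(\gamma v\gamma^*)_{ii}=\sum_{k,l}\gamma_{ik}v_{kl}\gamma_{il}^*,
\]
each term with $(k,l)\ne(i,i)$ is $O(\lambda\tau_i)$ by (\ref{weights}). The remaining term is $\det(\gamma_{ii})v_iJ$. Since $\gamma_{ii}$ is near the identity and $\gamma_{ii}\gamma_{ii}^*=\mathrm{Id}-\sum_{k\ne i}\gamma_{ik}\gamma_{ik}^*$, we have $\det\gamma_{ii}=1+O(\tau_i/U_i)$. So $v_i$ moves by $O(\lambda\tau_i)$, and $\mathcal U\cdot\mathcal B_\lambda\subset\mathcal B_{C\lambda}$.

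Thus each point of $\Omega$ is sent into $\mathcal B_{CR^\eps}$ by a set of $\gamma\in K$ of measure at least $|\mathcal U|$. Fubini's theorem gives $|\Omega|\,|\mathcal U|\le|\mathcal B_{CR^\eps}|$. Since $U_i\ge R$, this is (\ref{volume}).
\end{proof}

\begin{lemma}\label{lem-support}
Outside $\Omega$ we have $|P(x,u)|\lesssim R^{-N}(1+|x|+|u|)^{-N}$ for every $N$.
\end{lemma}

\begin{proof}
Write $(y,v)=(\gamma^{-1}x,\gamma^{-1}u\gamma)$. Note that $\|y\|\ge|x|/R$ and $\|v\|\gtrsim|u|/R^2$. We insert in the integral over $K$ a partition of unity
\[
1=\zeta_0(v)+\zeta_\fh(v)+\sum_A\zeta_A(v)
\]
by symbols of order zero for the norm $\|\cdot\|$. The function $\zeta_0$ is supported in $\|v\|\le R^\eps$, and the others in $\|v\|\ge R^\eps/2$. The function $\zeta_\fh$ is $H$-invariant and is supported where the component of $v$ in $\fh$ has norm $\gtrsim\|v\|$. Finally, $A$ runs over the basis vectors of the nonresonant spaces $\fk_\alpha$, and $\zeta_A$ is supported where
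\[
|\ip v{A'}|\gtrsim w_\alpha\|v\|,
\]
$A'$ being the other basis vector of $\fk_\alpha$.

\medskip\noindent\emph{The term $\zeta_0$.}
By Lemma \ref{lem-symbol}, $|\Psi(y,v)|\lesssim R^Ce^{-c\|y\|^2}$. This suffices if $\|y\|>R^\eps$. Otherwise, since $(x,u)\notin\Omega$, there is an $i$ with $\mathrm{dist}(v_i,t\Z)>R^\eps\tau_i$. Then $\tau_i<R$, so $i$ is alone in its cluster and $|b_i|\ge\beta_i/2$ on the support of $\varphi$.

Expand the $i$th factor of $h_z$ by (\ref{laguerre}). In the $m$th term, integrate by parts $N$ times against $e^{i(v_i\mp(2m+1)t)b_i}$. By (\ref{lagder}), each derivative costs $O(\delta_i^{-1}+(m+1)/\beta_i)$. After summing against $e^{-(2m+1)|b_i|}$, the total cost is
\[
O\big(R^C(\delta_i^{-1}+\beta_i^{-2})^N\big)=O(R^C\tau_i^N).
\]
Hence $|\Psi|\lesssim R^{C-\eps N}$, which suffices because here $|x|+|u|\lesssim R^3$.

\medskip\noindent\emph{The term $\zeta_\fh$.}
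By invariance of the cutoff, we may replace $\Psi$ by its average over $H$. By Weyl's formula for $H$, this average is a constant times
\[
\int_\fh\varphi^\sharp(\mu)\prod_Ih_z(y_I,\mu_I)\,e^{i\ip v\mu}\,d\mu .
\]
Here $\varphi^\sharp$ is the $H$-invariant extension of the average, over the Weyl group of $H$, of $\varphi\prod_{\alpha\text{ nonresonant}}\alpha^2$.

We use the smooth Chevalley theorem \cite{Da}: on a compact semisimple Lie algebra, restriction to a Cartan subalgebra is a Fr\'echet isomorphism from the smooth invariant functions onto the smooth Weyl-invariant functions. Apply it to $[\fh,\fh]$ after dilating by $R$, with the central variables as parameters. The support in $[\fh,\fh]$ is then bounded, and only finitely many algebras $\fh$ occur. We obtain $|\partial^N\varphi^\sharp|\lesssim R^N(1+|\mu|)^C$.

By (\ref{symbol}), each derivative in $\mu_I$ therefore costs $O(U_i)$, where $i\in I$. Integration by parts bounds the average by $R^C\|v\|^{-N}e^{-c\|y\|^2}$ on the support of $\zeta_\fh$, and this suffices.

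\medskip\noindent\emph{The terms $\zeta_A$.}
Let $\alpha$ join $i$ and $j$, with $\beta_i\ge\beta_j$. We first check that
\begin{equation}\label{gain}
\delta_\alpha w_\alpha\gtrsim\beta_j^{-1}+\theta_\alpha^{-1}.
\end{equation}
Either $\beta_i\approx\beta_j$ or $\delta_\alpha\approx\beta_i$, and in both cases $R\delta_\alpha\gtrsim\beta_i/\beta_j$. If $w_\alpha=U_i$, this gives
\[
\delta_\alpha w_\alpha\gtrsim1/\beta_j\ge\beta_i/\beta_j=\theta_\alpha^{-1}.
\]
Otherwise $w_\alpha^2=U_j\tau$ with $\tau=\min(\tau_i,\tau_j)$. Since $\delta_\alpha\ge\max(\delta_i,\delta_j)$, we have $\delta_\alpha\tau\ge1/\beta_i$. Therefore
\[
\delta_\alpha w_\alpha\theta_\alpha=\delta_\alpha\tau\ge1,\qquad(\delta_\alpha w_\alpha)^2=\frac{R\delta_\alpha}{\beta_j}\,\delta_\alpha\tau\gtrsim\beta_j^{-2}.
\]
This proves (\ref{gain}).

Now fix $b$ and integrate by parts on $K$ along the flow $\gamma\mapsto\gamma e^{sA}$. The phase $\ip vb$ has derivative $\pm\alpha(b)\ip v{A'}$, which is $\gtrsim\delta_\alpha w_\alpha\|v\|$ in absolute value. Since $\theta_\alpha A$ is admissible, Lemma \ref{lem-box} gives $\|\partial_s^lv\|\lesssim\theta_\alpha^{-l}\|v\|$. So each derivative of $\zeta_A$ or of $1/\ip v{A'}$ costs $O(\theta_\alpha^{-1})$.

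The flow moves only the components $y_i$ and $y_j$ of $y$. By (\ref{symbol}), each derivative of $h_z(y,b)$ thus costs $O(\beta_j^{-1})$, the powers of $\|y\|$ being absorbed by the Gaussian factor. By (\ref{gain}), each integration by parts gains $\|v\|^{-1}$. The resulting integrand is $O(R^C\|v\|^{-N}e^{-c|b|-c\|y\|^2})$, which finishes the proof.
\end{proof}

\addvspace{\medskipamount}\noindent{\it Proof of Proposition \ref{prop-upper}}.
For a root $\alpha$ joining $i$ and $j$, let $\beta_\alpha^+$ and $\beta_\alpha^-$ be the larger and the smaller of $\beta_i,\beta_j$. The Fourier transform of $P$ in $u$ is a constant times the product of $h_z$ with the invariant extension of the Weyl average of $\varphi$. By Plancherel's theorem and (\ref{L2}),
\[
\|P\|_2^2\lesssim\int\varphi^2\Delta^2e^{-c|b|}\,db\lesssim\prod_{i=1}^r\beta_i\prod_\alpha\delta_\alpha^2\lesssim\prod_{i=1}^r\delta_i\prod_\alpha(\beta_\alpha^+)^2 .
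\]
For the last step, note that $\delta_\alpha\lesssim\beta_\alpha^+$ for every root. Unless $\delta_i\approx\beta_i$, the index $i$ has a root with $\delta_\alpha/\beta_\alpha^+\lesssim\delta_i/\beta_i$, and each root is used by at most two indices.

We multiply by (\ref{volume}), using $w_\alpha/\theta_\alpha=R/\beta_\alpha^-$ and
\[
\delta_i\min(1,\tau_i/R)\le\beta_i\min\big(1,(R\beta_i^2)^{-1}\big).
\]
Put $\lambda_i=R\beta_i\in[1,R]$. Since $d=\dim V_0+3r+2\,\#\{\alpha\}$, we find
\[
\|P\|_2^2\,|\Omega|\lesssim R^{d+C\eps}\prod_{i=1}^r\lambda_i^{-2}\min(1,R\lambda_i^{-2})\prod_\alpha\Big(\frac{\beta_\alpha^+}{\beta_\alpha^-}\Big)^2 .
\]
Order the indices so that $\lambda_1\ge\dots\ge\lambda_r$. Counting roots, the right side becomes
\[
R^{d+C\eps}\prod_{i=1}^r\lambda_i^{e_i}\min(1,R\lambda_i^{-2}),\qquad e_i=\begin{cases}2n-4i,&\K=\C,\\2n+2-8i,&\K=\R.\end{cases}
\]
Each $e_i$ is even. The $i$th factor is at most $1$ if $e_i\le0$, and at most $R^{e_i-1}$ if $e_i\ge2$. Hence $\|P\|_2^2|\Omega|\lesssim R^{D+C\eps}$.

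On $\Omega$ we have $|x|+|u|^{1/2}\lesssim R^{1+\eps}$. We apply the Cauchy--Schwarz inequality on $\Omega$ and Lemma \ref{lem-support} outside $\Omega$, then sum over the $O((\log R)^C)$ pieces and rename $\eps$.
\hfill$\Box$\par\addvspace{\medskipamount}

The two bounds match.

\begin{theorem}\label{thm-heat}
On $G_n(\K)$, with $D$ given by (\ref{defD}), for every $\eps>0$ and all $z$ with $\mathrm{Re}\,z>0$,
\[
c_\eps\left(\frac{|z|}{\mathrm{Re}\,z}\right)^{D/2-\eps}\le\|p_z\|_{L^1}\le C_\eps\left(\frac{|z|}{\mathrm{Re}\,z}\right)^{D/2+\eps}.
\]
\end{theorem}

\begin{proof}
By dilation and conjugation we may take $z=1+it$ with $t\ge0$. The upper bound is Proposition \ref{prop-upper}. For large $t$, the lower bound follows from Proposition \ref{prop-lower} with $R=t$ and with $k$ chosen as after (\ref{count}). For bounded $t$ it follows from $\int p_z=1$.
\end{proof}

\begin{remark}
The group $G_1(\C)\cong G_2(\R)$ is the Heisenberg group, and we find the exponent $3/2=d/2$. On $G_4(\R)$, a dominant piece has $\beta_1=1$ and $\beta_2=1/R$. Its squared $L^2$ norm is of order $1/R$, and (\ref{volume}) gives the volume $R^{12+C\eps}$. This accounts for $D=11$, whereas $d=10$.
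\end{remark}

\section{Spectral multipliers}

\subsection{The sharp exponent on the model groups}

The estimate (\ref{disjoint}) says that the test functions for different times are essentially disjointly supported. This yields an extra half derivative.

\begin{proposition}\label{prop-necessary}
Let $G(\fz)$ be as in case (I) or (II), with $k\ge1$. Suppose that (\ref{MH}) holds for all $1<p<\infty$ and all Schwartz functions $F$ on $[0,\infty)$, even with the larger $C^s$ norm in place of the $H^s$ norm. Then $s\ge(D'+1)/2$.
\end{proposition}

\begin{proof}
Let $(\xi_t)_{t\in\mathcal T}$ be independent uniform signs, and put
\[
W(\lambda)=\sum_{t\in\mathcal T}\xi_te^{-it\lambda},\qquad F(\lambda)=e^{-\lambda/2}W(\lambda),\qquad T=\sum_{t\in\mathcal T}\xi_tT_t .
\]
Up to a factor $e^{-iR\lambda}$, $W$ is a trigonometric polynomial of degree $O(R)$ with random signs. The Salem--Zygmund inequality \cite{SZ} gives $\mathbb E\|W\|_\infty\lesssim\sqrt{R\log R}$. By Bernstein's inequality, the decay of $e^{-\lambda/2}$ and interpolation,
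\[
|F(0)|+\sup_{r>0}\|\chi_0F(r\,\cdot)\|_{C^s}\lesssim R^s\|W\|_\infty .
\]
We have $F(-L)p_{1/2}=\sum_t\xi_tp_{1+it}$. Cross terms vanish in expectation, so Proposition \ref{prop-lower} gives
\[
\mathbb E\int\big(F(-L)p_{1/2}\big)\,\overline T=\sum_{t\in\mathcal T}\int p_{1+it}\overline{T_t}\gtrsim R^{1+D'/2}.
\]
Let $q>2$, and let $p$ be the conjugate exponent. Interpolating (\ref{disjoint}) with the $L^2$ bound, we get $\|T\|_q\lesssim R^{C\eps+C/q}$ for every choice of signs. The hypothesis therefore implies
\[
R^{1+D'/2}\lesssim R^s\sqrt{R\log R}\;R^{C\eps+C/q}.
\]
Let $R\to\infty$, and then $\eps\to0$ and $q\to\infty$.
\end{proof}

\begin{theorem}\label{thm-mult}
On $G_n(\C)$ with $n\ge3$, and on the free step-two group $G_n(\R)$ with $n\ge4$,
\[
\varsigma(L)=\frac{D+1}2>\frac d2 .
\]
For $s>(D+1)/2$, the operators in (\ref{MH}) are also of weak type $(1,1)$.
\end{theorem}

\begin{proof}
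The lower bound follows from Proposition \ref{prop-necessary} and (\ref{count}).

For the upper bound, let $s>(D+1)/2$, and let $F$ be supported in $[1/2,2]$. Put $F_1(\lambda)=e^\lambda F(\lambda)$. By Fourier inversion, the convolution kernel of $F(-L)$ is
\[
k_F=\frac1{2\pi}\int_\R\widehat{F_1}(t)\,p_{1-it}\,dt .
\]
For small $\eta,\eps>0$, Proposition \ref{prop-upper} and the Cauchy--Schwarz inequality give
\[
\int|k_F|\,(1+|x|+|u|^{1/2})^\eta\lesssim\int_\R|\widehat{F_1}(t)|\,(1+|t|)^{D/2+\eta+\eps}\,dt\lesssim\|F\|_{H^s}.
\]
The left- and right-invariant derivatives of $k_F$ satisfy the same estimate, because $k_F=k_{F_1}*p_1=p_1*k_{F_1}$.

The conclusion is now the standard argument of \cite{Ch} and \cite{MaMe}. Decompose a general $F$ dyadically. By dilation, these estimates show that the sum of the kernels satisfies H\"ormander's integral condition. Calder\'on--Zygmund theory then gives the weak type $(1,1)$ bound and (\ref{MH}).
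\end{proof}

\begin{remark}
The first values are as follows.
\[
\begin{array}{c|ccccc}
&G_4(\R)&G_5(\R)&G_6(\R)&G_3(\C)&G_4(\C)\\ \hline
d&10&15&21&15&24\\
2\varsigma&12&19&27&17&28\\
Q&16&25&36&24&40
\end{array}
\]
In both families $2\varsigma/Q\to3/4$. On $G_3(\R)$, Proposition \ref{prop-necessary} with $k=2$ gives $\varsigma\ge3$, which is the exact value found in \cite{MM1}. Thus a free step-two group has $\varsigma=d/2$ if and only if it has at most three generators.
\end{remark}

Next we show that the bound $Q/2$ cannot be replaced by any smaller fixed multiple of $Q$, even for groups where $Q$ is close to $2d$.

\begin{theorem}\label{thm-Q}
There is a sequence of step-two stratified groups along which
\[
\frac{\varsigma(L)}{Q/2}\to1\qquad\text{and}\qquad\frac{\varsigma(L)}{d/2}\to2 .
\]
\end{theorem}

\begin{proof}
Take case (II) with $k=j^2$. Then $\dim_\R V=2j^2+2j$ and $\dim\fz=2j^3+j^2+1$, so $d\sim2j^3$ and $Q\sim4j^3$ as $j\to\infty$. Proposition \ref{prop-necessary} and the bound of \cite{Ch}, \cite{MaMe} give
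\[
4j^3+j^2+2j+1\le2\varsigma(L)\le Q,
\]
and the result follows.
\end{proof}

\subsection{Compact fibrations and other manifolds}

Let $\M$ be a complete sub-Riemannian manifold with a smooth positive measure. Let $L_\M$ be its sub-Laplacian, the divergence of the horizontal gradient. We say that $G=G_n(\K)$ is \emph{tangent} to $\M$ at a point if there are coordinates $(x,u)\in G$ centered there, and a local orthonormal horizontal frame $(Y_i)$, with the following property: the pullback of $\kappa Y_i$ by $(x,u)\mapsto(\kappa x,\kappa^2u)$ converges to $X_i$ in $C^\infty_{\rm loc}$ as $\kappa\to0$. This is the usual nilpotent approximation.

For instance, equip $SU(n+1)$ or $SO(n+1)$ with the left-invariant horizontal space formed by the matrices
\[
\begin{pmatrix}0&x\\-x^*&0\end{pmatrix},\qquad x\in\K^n,
\]
with norm $|x|$. This is the horizontal space of the fibration over $\mathbb{CP}^n$ or $\bS^n$. The bracket of two such matrices is block diagonal and is determined by its upper block $x'x^*-xx'^*$. By the Campbell--Hausdorff formula, the tangent group is $G_n(\K)$.

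\begin{theorem}\label{thm-manifold}
Let $n\ge3$ if $\K=\C$, and $n\ge4$ if $\K=\R$. If $G_n(\K)$ is tangent to $\M$ at some point, then
\[
\varsigma(L_\M)\ge\frac{D+1}2>\frac{\dim\M}2 .
\]
In particular, this holds for the horizontal Laplacians of $SU(n+1)\to\mathbb{CP}^n$, $n\ge3$, and of $SO(n+1)\to\bS^n$, $n\ge4$.
\end{theorem}

\begin{proof}
We use the transplantation argument of \cite{KST} and \cite{Ma}. Normalize the measure to have density $1$ at the origin of the chart. For $f\in L^2(G)$, let $I_\kappa f$ be equal to $\kappa^{-Q/2}f(x/\kappa,u/\kappa^2)$ in a fixed small coordinate neighborhood, and to zero elsewhere. The operators $I_\kappa$ are uniformly bounded and preserve inner products in the limit $\kappa\to0$. For $f\in C_c^\infty(G)$,
\[
\|\kappa^2L_\M I_\kappa f-I_\kappa Lf\|_2\to0 .
\]
Consider the functions $F\in C_0[0,\infty)$ such that
\[
\|F(-\kappa^2L_\M)I_\kappa f-I_\kappa F(-L)f\|_2\to0\qquad\text{for all }f\in L^2(G).
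\]
They form a closed algebra. It contains $(1+\lambda)^{-1}$, because $(1-L)C_c^\infty(G)$ is dense in $L^2(G)$. By the Stone--Weierstrass theorem it is all of $C_0[0,\infty)$.

For $f_1,f_2\in C_c^\infty(G)$ and conjugate exponents $p,q$, we have $\|I_\kappa f_1\|_p\|I_\kappa f_2\|_q\to\|f_1\|_p\|f_2\|_q$. Hence
\[
\|F(-L)\|_{L^p\to L^p}\le\liminf_{\kappa\to0}\|F(-\kappa^2L_\M)\|_{L^p\to L^p}.
\]
The right side of (\ref{MH}) is invariant under dilations of $F$. So (\ref{MH}) on $\M$ implies (\ref{MH}) on $G$ for Schwartz functions, and Proposition \ref{prop-necessary} applies.
\end{proof}

\begin{remark}
A distribution of rank $n$ on a manifold of dimension $n(n+1)/2$ has tangent group $G_n(\R)$ at every point where its step is two. For $n\ge4$, the inequality $\varsigma>d/2$ is therefore stable under perturbation, and it is the generic behavior in these dimensions.
\end{remark}

\begin{remark}
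On right $SU(n)$-invariant functions, the horizontal Laplacian of $SU(n+1)$ is the sub-Laplacian of the CR sphere studied in \cite{BW}. For that operator the exponent is half the dimension \cite{CKS}. For $n\ge3$ this property is thus lost when the Hopf bundle is replaced by the $U(n)$-bundle over the same base. On these compact groups we have proved only the lower bound, and we do not know whether it is an equality.
\end{remark}

\end{document}
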